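\documentclass{amsart}

\usepackage{amssymb,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Isom}{\mathrm{Isom}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\tN}{\widetilde{N}}

\title[Spaces that are transitive up to an additive error]{On the growth of a doubling space that is transitive up to an additive error}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By theorems of Gromov, Trofimov and Pansu, a vertex-transitive graph of polynomial growth has an integer growth degree and a Carnot group as its asymptotic cone. We show that exact symmetries are not needed: if a doubling length space is transitive under maps that change distances by a bounded amount, or by $O(r^a)$ at scale $r$ with $a<1$, then its growth degree is an integer and all its asymptotic cones are Carnot groups of one type. We also show that homogeneity of the asymptotic cones alone does not imply this.
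\end{abstract}

\maketitle

Gromov's theorem says that a finitely generated group of polynomial growth is virtually nilpotent \cite{Gro}. It has two consequences that mention only the geometry of the group: the degree of growth is an integer \cite{Gui}, and the asymptotic cone is a Carnot group \cite{Pansu}. Both extend to vertex-transitive graphs \cite{Tro} and to locally compact groups \cite{Los,Bre}, and there is a version of Gromov's theorem for approximate subgroups \cite{BGT}. In all of these results one starts from a group whose elements preserve the geometry exactly.

It is natural to ask what remains when the symmetries are only approximate. A graph is called \textit{roughly transitive} if any vertex can be moved to any other by a quasi-isometry with fixed constants. Benjamini asked whether an infinite roughly transitive graph must be quasi-isometric to a homogeneous space \cite{Ben}. For a doubling graph, being quasi-isometric to a proper homogeneous length space forces the growth degree to be an integer. Benjamini, Finucane and Tessera identified the scaling limit of finite roughly transitive graphs whose volume is not much larger than their diameter \cite{BFT}. The basic difficulty is that the given maps do not form a group, since errors add up under composition.

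We settle the question of the growth degree in the case where the multiplicative constant is $1$. The additive error may even be unbounded.

\begin{defn}\label{def_trans}
Let $0\le a<1$. We say that a metric space $X$ is \textit{$O(r^a)$-transitive} if there is a constant $C$ with the following property: for all $x,x'\in X$ there is a map $g:X\to X$ with $g(x)=x'$ and
$$|d(gu,gv)-d(u,v)|\le C\,(1+d(x,u)+d(x,v))^a\quad\text{for all } u,v\in X.$$
\end{defn}

The maps need not be continuous or surjective. The case $a=0$ contains all spaces that are transitive under $(1,C)$-quasi-isometries. Errors of the form $O(r^a)$ are those of Cornulier's sublinear equivalences \cite{Cor}.

We call $X$ \textit{doubling} if, for some $D$ and all $r\ge1$, each ball of radius $2r$ is covered by $D$ balls of radius $r$. Let $V(x,r)$ be the least number of unit balls that cover $B_r(x)$. The \textit{growth degree} of $X$ is
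$$\lim_{r\to\infty}\frac{\log V(x,r)}{\log r},$$
if this limit exists. On a graph of bounded degree, $V(x,r)$ is comparable to the number of vertices in $B_r(x)$. The \textit{type} of a Carnot group is the list $(n_1,\dots,n_s)$ of the dimensions of its layers.

Our main result is the following.

\begin{thmA}
Let $X$ be a doubling length space that is $O(r^a)$-transitive for some $a<1$. Then all asymptotic cones of $X$ are sub-Finsler Carnot groups of one and the same type $(n_1,\dots,n_s)$. The growth degree of $X$ exists and equals the integer $\sum_j jn_j$.
\end{thmA}

In particular, a doubling graph of bounded degree that is transitive under $(1,C)$-quasi-isometries has $|B_r(x)|=r^{Q+o(1)}$ for an integer $Q$. For vertex-transitive graphs, doubling is equivalent to polynomial growth \cite{Tro}. In our setting we do not know whether polynomial growth would suffice. We also do not prove that $X$ is quasi-isometric to a homogeneous space, or that its asymptotic cone is unique (see Conjecture \ref{conj}).

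The errors in Definition \ref{def_trans} disappear after blowing down, so every asymptotic cone of $X$ is homogeneous. Le Donne showed that a proper geodesic space that is homogeneous and self-similar is a Carnot group \cite{LD}. Here nothing is assumed to be self-similar, and homogeneity of the cones is not enough.

\begin{thmB}
For every $Q\in(3,4)$, there is a doubling length metric on $\R^3$ of growth degree $Q$ such that every asymptotic cone, with arbitrary base points, has a transitive isometry group.
\end{thmB}

The example comes from two homogeneous geometries. The Riemannian Heisenberg group has growth exponent $3$ at small scales and $4$ at large scales. The universal cover of the group of Euclidean motions of the plane, with a contact distance, has exponent $4$ at small scales and $3$ at large scales. The space in Theorem B alternates between the two forever. To prove Theorem A we have to show that an $O(r^a)$-transitive space cannot do so.

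We outline how this is done. For an asymptotic cone $Y$ of $X$, we compare the tangent cone of $Y$ with the asymptotic cones of $Y$. These two ends are Carnot groups. We attach to them an integer that can change in only one direction from the small end to the large end, and a critical rescaling argument then shows that it does not change at all (Lemma \ref{crit}). Doing this with three integers in turn gives the three parts of the next theorem.

\begin{thm}\label{thm_steps}
Let $X$ be as in Theorem A. Then there is an integer $n$ such that every asymptotic cone $Y$ of $X$ satisfies:\\
(1) $Y$ and all asymptotic cones of $Y$ are manifolds of dimension $n$;\\
(2) $Y$ is a simply connected nilpotent Lie group with a left-invariant metric;\\
(3) $Y$ is a Carnot group.
\end{thm}

For (1) the integer is the dimension, and for (3) it is the Hausdorff dimension. The main step is (2), which fails for the space in Theorem B. The Hausdorff dimension can drop only when the symmetries that move points start to rotate directions, as they do in the group of Euclidean motions. The maps in Definition \ref{def_trans} are defined on all of $X$, so these rotations are still present at all larger scales. We record them in a compact linear group which can only grow with the scale, and we use the number of its invariant tensors as the integer.

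Section \ref{sec_pre} collects what we need about Carnot groups and homogeneous length spaces. Section \ref{sec_dim} contains the critical rescaling lemma and the proof of Theorem \ref{thm_steps}(1). Parts (2) and (3) and Theorem A are proved in Section \ref{sec_carnot}. Theorem B is proved in Appendix \ref{app}.

\tableofcontents

\section{Preliminaries}\label{sec_pre}

\noindent\textbf{1.1 Asymptotic cones and limits of maps}

Balls are closed, and \textit{homogeneous} means that the isometry group is transitive. Let $X$ be a doubling length space. If $r_i\to\infty$ and $x_i\in X$, then a subsequence of $(r_i^{-1}X,x_i)$ converges in the pointed Gromov--Hausdorff sense. We call the limit $(Y,y)$ an \textit{asymptotic cone} of $X$. It is a proper length space and is doubling at all scales. Its Hausdorff dimension is at most $\log_2D$.

\begin{lem}\label{cone_hom}
Suppose that $X$ is also $O(r^a)$-transitive. Then every asymptotic cone $(Y,y)$ is homogeneous and does not depend on the choice of the points $x_i$. Every isometric embedding $Y\to Y$ is surjective.
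\end{lem}

\begin{proof}
Let $(Y,y)$ and $(Y',y')$ be limits of $(r_i^{-1}X,x_i)$ and $(r_i^{-1}X,x_i')$. The maps from $x_i$ to $x_i'$ and from $x_i'$ to $x_i$ subconverge to pointed isometric embeddings $Y\to Y'$ and $Y'\to Y$. A pointed isometric embedding of a proper space into itself is onto, because it maps each of the compact balls about the base point into itself. Hence both embeddings are isometries. Letting $x_i'$ converge to an arbitrary point of $Y$, we see that $Y$ is homogeneous. Any isometric embedding $Y\to Y$ can therefore be composed with an isometry so as to fix $y$, and so it is onto.
\end{proof}

We use equivariant Gromov--Hausdorff convergence \cite{FY} for triples $(Z,z,S)$, where $S$ is a set of maps $Z\to Z$. Suppose $(Z_i,z_i)\to(Y,y)$. Maps $g_i:Z_i\to Z_i$ converge to $g:Y\to Y$ if $g_iu_i\to gu$ whenever $u_i\to u$. We write
$$(Z_i,z_i,S_i)\overset{GH}\longrightarrow(Y,y,S)$$
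if every $g\in S$ is a limit of maps $g_i\in S_i$, and every limit of such maps along a subsequence lies in $S$. Suppose that on each ball of fixed radius about $z_i$ the maps in $S_i$ change distances by $o(1)$, uniformly over $S_i$. Then a subsequence of the triples converges, by the Arzel\`a--Ascoli theorem, and $S$ is a closed set of isometric embeddings. As in the case of groups, this convergence comes from a pseudometric: one identifies a map with its graph and uses pointed Hausdorff distances.\\

\noindent\textbf{1.2 Carnot groups}

A \textit{Carnot group} $N$ is a simply connected nilpotent Lie group with a stratification $\n=V_1\oplus\dots\oplus V_s$, where $[V_1,V_j]=V_{j+1}$, together with the Carnot--Carath\'eodory distance of a norm on $V_1$. We allow $N$ to be a point. It is isometric to each of its rescalings. The Haar measure of a ball of radius $r$ is proportional to $r^{Q(N)}$, where
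$$Q(N)=\sum_j j\dim V_j$$
is the Hausdorff dimension. An isometry between Carnot groups is a group isomorphism followed by a left translation \cite{KL}. We call the isomorphism its \textit{linear part}; it preserves the layers. Let $O(N)$ be the compact group of isometric automorphisms of $N$. For a closed subgroup $H\le O(N)$ and $k\ge1$, put
$$I_k(H)=\dim(\n^{\otimes k})^H=\int_H(\tr\, h)^k\,dh .$$
This integer depends only on the isometry class of the triple $(N,e,N\rtimes H)$.

\begin{lem}\label{carnot_cpt}
Let $N_i$ be Carnot groups of bounded dimension and let $H_i\le O(N_i)$ be closed subgroups. Then along a subsequence
$$(N_i,e,N_i\rtimes H_i)\overset{GH}\longrightarrow(N,e,N\rtimes H),$$
where $N$ is a Carnot group of the same type as $N_i$ and $H\le O(N)$ is closed. For each $k$, we have $I_k(H_i)=I_k(H)$ for all large $i$.
\end{lem}

\begin{proof}
We may assume that all $N_i$ have type $(n_1,\dots,n_s)$. By John's theorem, we can identify the first layers with $\R^{n_1}$ so that a subsequence of the norms converges to a norm. Let $F$ be the free nilpotent Lie group of step $s$ on $\R^{n_1}$, with Lie algebra $\mathfrak f$. Then $N_i=F/\exp\mathfrak p_i$ for a graded ideal $\mathfrak p_i$, and $N_i$ carries the quotient of the distance that the $i$-th norm defines on $F$.

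Along a subsequence, $\mathfrak p_i$ converges in the Grassmannian to a graded ideal $\mathfrak p$ with the same dimension in each degree. The distances on $F$ converge locally uniformly, and $\exp\mathfrak p_i\to\exp\mathfrak p$ as closed subsets. Hence $N_i$ converges to $N=F/\exp\mathfrak p$, which has the same type.

The groups $H_i$ are uniformly bounded subgroups of $GL(n_1,\R)$, so they subconverge in the Hausdorff sense to a compact group $H$. This group preserves the limit norm and $\mathfrak p$, and the triples converge. Any weak limit of the Haar measures of the $H_i$ is an $H$-invariant probability measure on $H$, so it is the Haar measure. The traces on $\mathfrak f/\mathfrak p_i$ converge uniformly to the traces on $\mathfrak f/\mathfrak p$. Thus the integers $I_k(H_i)$ converge to $I_k(H)$.
\end{proof}

\noindent\textbf{1.3 The two ends of a homogeneous length space}

In this subsection, $(Y,y)$ is a proper homogeneous length space that is doubling at all scales. By \cite{MZ} (see also \cite{Gro}), $\Isom(Y)$ is a Lie group and $Y$ is a manifold on which it acts smoothly. By Berestovskii's theorem \cite{Ber}, the distance is the Carnot--Carath\'eodory distance of an invariant bracket-generating distribution $\Delta$ with an invariant norm. Put $\Delta^0=0$, $\Delta^1=\Delta$ and $\Delta^{j+1}=\Delta^j+[\Delta,\Delta^j]$. Let $N_-$ be the Carnot group with Lie algebra $\bigoplus_j\Delta^j_y/\Delta^{j-1}_y$. It has the same dimension as $Y$. An isometry $h$ that fixes $y$ induces an element $\bar h\in O(N_-)$, and $\tr\,\bar h=\tr\,dh_y$.

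\begin{lem}\label{small_end}
As $t\to0$, $(t^{-1}Y,y)$ converges to $(N_-,e)$. Suppose that $t_i\to0$, that $g_i\to h$ in $\Isom(Y)$, and that $d(g_iy,y)=O(t_i)$. Then every limit of $g_i$ on $N_-$ has linear part $\bar h$.
\end{lem}

\begin{proof}
The first statement is Mitchell's theorem \cite{Mit}; see \cite{Bel}, and \cite{ALN} for general norms. It holds in the following form. Let $E_1,\dots,E_m$ be a frame of $\Delta$ near $y$. In rescaled privileged coordinates, the distances $t^{-1}d$ converge to the distance of $N_-$, and the fields $tE_j$ converge to a left-invariant frame $\hat E_j$ of the first layer.

Since $g_i\to h$ in $C^1$, the matrix of $(g_i)_*$ in the frame $E_j$ converges, uniformly on balls of radius $O(t_i)$ about $y$, to the matrix $(c_{lj})$ of $dh_y|_{\Delta_y}$. So a limit of $g_i$ maps the integral curves of $\hat E_j$ to those of $\sum_lc_{lj}\hat E_l$. Its linear part therefore agrees with $\bar h$ on the first layer, and hence everywhere.
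\end{proof}

For the large end we use a theorem of Losert \cite{Los}: a compactly generated locally compact group of polynomial growth with no nontrivial compact normal subgroup is a closed cocompact subgroup of some $\tN\rtimes L$, where $\tN$ is a simply connected nilpotent Lie group and $L$ is a compact group of automorphisms of $\tN$. We write $\n=\gamma_1\supset\gamma_2\supset\cdots$ for the lower central series of the Lie algebra of $\tN$, and $N_+$ for the group with Lie algebra $\bigoplus_j\gamma_j/\gamma_{j+1}$. The next lemma is an equivariant form of results of Pansu and Breuillard \cite{Pansu,Bre}, without the uniqueness of the limit.

\begin{lem}\label{large_end}
Let $G$ be a closed transitive subgroup of $\Isom(Y)$. There are $\tN$ and $L$ as above, a homomorphism $G\to\tN\rtimes L$ whose $L$-component $\ell:G\to L$ has dense image, and an equivariant map $\varphi:Y\to\tN$ with $\varphi(y)=e$, such that the following hold.\\
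(1) We have $\dim\tN\le\dim Y$. If equality holds, then $\varphi$ is a diffeomorphism.\\
(2) Every sequence $t_i\to\infty$ has a subsequence along which $(t_i^{-1}Y,y)$ converges to $N_+$ with some Carnot metric. The group $L$ acts on $N_+$ by isometric automorphisms. If $g_i\in G$, $d(g_iy,y)=O(t_i)$ and $\ell(g_i)\to l$, then every limit of $g_i$ on $N_+$ has linear part $l$.
\end{lem}

\begin{proof}
(1) The stabilizer $G_y$ is compact and $Y$ is connected, so $G$ has finitely many components. It has polynomial growth because $Y$ is doubling. Let $W$ be its maximal compact normal subgroup and apply Losert's theorem to $\bar G=G/W$. We replace $L$ by the closure of $\ell(G)$. Let $M\supset G_y$ be a maximal compact subgroup of $G$. After a conjugation, $\bar M=M/W$ lies in $L$.

The space $(\tN\rtimes L)/\bar M$ fibers over $(\tN\rtimes L)/\bar G$ with contractible fiber $G/M$, and it is homotopy equivalent to $L/\bar M$. So the closed manifolds $(\tN\rtimes L)/\bar G$ and $L/\bar M$ are homotopy equivalent and have equal dimensions. This says that $\dim G/M=\dim\tN$.

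The group $G$ acts properly on $\tN$ by affine maps. The stabilizer of $e$ is compact and contains $M$, so it equals $M$. The orbit of $e$ is thus open and closed, and $\tN=G/M$. Let $\varphi:Y=G/G_y\to G/M$ be the projection. It is a fiber bundle. If the dimensions agree, it is a connected covering of a simply connected manifold, and hence a diffeomorphism.

(2) Choose $L$-invariant subspaces $V_j$ with $\gamma_j=V_j\oplus\gamma_{j+1}$, and identify $\tN$ with $\n$. Let $\delta_t$ be multiplication by $t^j$ on $V_j$; it commutes with $L$. As $t\to\infty$, the products
$$v\cdot_tv'=\delta_t^{-1}(\delta_tv\cdot\delta_tv')$$
converge locally uniformly to the product of $N_+$. By the \v{S}varc--Milnor lemma, $\varphi$ is a quasi-isometry to $\tN$ with an $\tN\rtimes L$-invariant Riemannian metric. By \cite{Gui}, the Riemannian distance from $e$ to $v=\sum v_j$ is comparable to $\max_j\|v_j\|^{1/j}$, up to an additive constant.

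Put $\psi_t=\delta_t^{-1}\circ\varphi$, a surjective map. It follows that on balls of radius $O(t)$, the rescaled distance $t^{-1}d(u,u')$ is comparable to a fixed Carnot distance between $\psi_tu$ and $\psi_tu'$ in $N_+$, up to an additive $o(1)$. So along a subsequence the maps $\psi_{t_i}$ realize a convergence $(t_i^{-1}Y,y)\to(N_+,d_\infty,e)$, where $d_\infty$ is a length metric that is bi-Lipschitz to the Carnot distance.

If $g\in G$ has image $(v,l)\in\tN\rtimes L$, then
$$\psi_t(gu)=(\delta_t^{-1}v)\cdot_t l(\psi_tu).$$
Hence the limits of the $g_i$ in the statement have the form $u\mapsto p\cdot l(u)$. A constant sequence $g$ has limit $\ell(g)$, so $L$ preserves $d_\infty$ by density. Since $G$ is transitive, every $p\in N_+$ occurs, so left translations also preserve $d_\infty$. By \cite{Ber}, $d_\infty$ is the Carnot--Carath\'eodory distance of a left-invariant normed distribution. This distribution is $V_1$, because bi-Lipschitz metrics have the same rectifiable curves.
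\end{proof}

Note that the representation of $L$ on the Lie algebra of $N_+$ is equivalent to its representation on $\n$.

\section{Dimension of the asymptotic cones}\label{sec_dim}

In this section we prove Theorem \ref{thm_steps}(1). The tool is an abstract version of Pan's critical rescaling argument \cite{Pan19,Pan21}, which was used in \cite{Pan21} to show that the geodesic limit orbits of a fundamental group are Euclidean spaces of one dimension. In dynamical terms it reflects the chain transitivity of limit sets \cite{Con}.

Let $(p_m)_{m\ge1}$ be a sequence in a pseudometric space such that every subsequence has a convergent subsequence. We call $(q_m)_{m\in\Z}$ a \textit{limit trajectory} if there are $m_i\to\infty$ with $p_{m_i+m}\to q_m$ for every $m\in\Z$.

\begin{lem}\label{crit}
Let $F_1,\dots,F_J$ be compact sets at positive distance from each other. Suppose that every limit trajectory has indices $\nu_-\le\nu_+$ with
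$$\lim_{m\to-\infty}d(q_m,F_{\nu_-})=0,\qquad\lim_{m\to+\infty}d(q_m,F_{\nu_+})=0.$$
Then there is $\nu$ such that $\nu_-=\nu_+=\nu$ for every limit trajectory.
\end{lem}

\begin{proof}
A \textit{$k$-run of level $\nu$} is a set of $k$ consecutive integers $m$ with $d(p_m,F_\nu)\le1/k$. Fix $k_0$ such that no point is within $1/k_0$ of two of the sets $F_\nu$.

\textbf{Claim 1:} For each $k$ there is $T$ such that every interval of length $T$ in $[T,\infty)$ contains a $k$-run. Otherwise there are longer and longer intervals without a $k$-run, going to infinity. Their midpoints give a limit trajectory $q$. But $d(q_m,F_{\nu_+})<1/k$ for all large $m$, and this produces $k$-runs in those intervals.

Suppose that two different indices occur at the ends of limit trajectories. Let $\nu$ be the larger one. Call the levels $\ge\nu$ \textit{high} and the other levels \textit{low}. For each $k$ there are arbitrarily late high $k$-runs and arbitrarily late low $k$-runs. For $k\ge k_0$, a \textit{$k$-descent} is an interval that begins with a high $k$-run and ends with a low $k$-run. So there are arbitrarily late $k$-descents. If $k>k_0$, a $k$-descent is also a $(k-1)$-descent.

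\textbf{Claim 2:} There is $T_k$ such that every $k$-descent in $[T_k,\infty)$ contains a $k$-descent of length at most $T_k$. To see this, take the last high $k$-run in the given descent. Either the descent ends within the next $T$ integers, or these integers contain a $k$-run by Claim 1, and that run is low.

For each $k$, we apply Claim 2 repeatedly to a sufficiently late $k$-descent. We obtain intervals
$$[k,\infty)\supset U_{k,k}\supset U_{k,k-1}\supset\dots\supset U_{k,k_0},$$
where $U_{k,j}$ is a $j$-descent of length at most $T_j$. Let $m_k$ be the first element of $U_{k,k_0}$; these are the critical scales. Along a subsequence, the $m_k$ define a limit trajectory $q$, and for each $j$ the interval $U_{k,j}-m_k$ is eventually a fixed interval $[\alpha_j,\beta_j]\supset[0,\beta_{k_0}]$.

The high run at the beginning of $U_{k,j}$ does not contain $m_k+\beta_{k_0}$, and the low run at its end does not contain $m_k$. Each of these runs has $j$ elements. Hence $\alpha_j\to-\infty$ and $\beta_j\to+\infty$. Now $q_{\alpha_j}$ is within $1/j$ of a high set and $q_{\beta_j}$ is within $1/j$ of a low set. So $\nu_-\ge\nu>\nu_+$ for $q$, a contradiction.
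\end{proof}

Theorem \ref{thm_steps}(1) follows from Lemma \ref{cone_hom} and the next proposition.

\begin{prop}\label{dim}
Let $(X,x)$ be a doubling length space whose asymptotic cones based at $x$ are all homogeneous. Then there is $n$ such that each of these cones $Y$, and each asymptotic cone of $Y$, has dimension $n$.
\end{prop}

\begin{proof}
Let $p_m=(2^{-m}X,x)$. The limit trajectories are $q_m=(2^{-m}Y,y)$, where $(Y,y)$ is an asymptotic cone, and every asymptotic cone appears up to scaling. For each $d\le\log_2D$, the Carnot groups of dimension $d$ form a compact set by Lemma \ref{carnot_cpt}. These sets are disjoint. We list them in order of decreasing $d$.

As $m\to-\infty$, $q_m$ approaches the set with $d=\dim Y$, by Lemma \ref{small_end}. As $m\to+\infty$, it approaches the set with $d=\dim\tN\le\dim Y$, by Lemma \ref{large_end}. So Lemma \ref{crit} applies and gives the result.
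\end{proof}

\section{Carnot structure of the asymptotic cones}\label{sec_carnot}

From now on $X$ is as in Theorem A and $n$ is as in Proposition \ref{dim}. Fix $x\in X$ and write $|u|=d(x,u)$. Fix $b>0$ with $a+b<1$. For $s\ge1$, let $S(s)$ be the set of all maps $g:X\to X$ such that
$$|d(gu,gv)-d(u,v)|\le s^b(s+|u|+|v|)^a\quad\text{for all }u,v\in X.$$
These sets increase with $s$. When $s^b\ge C$, the set $S(s)$ contains the maps of Definition \ref{def_trans} from $x$ to every point of $X$. On a ball of radius $O(s)$ about $x$, its elements change distances by $O(s^{a+b})=o(s)$.

The sets $S(s)$ are not closed under composition. The factor $s^b$ is there so that a composition is admitted after a bounded increase of the scale.

\begin{lem}\label{compose}
Let $g\in S(s)$ and $h\in S(s')$. Let $\sigma\ge\max(s,s')$ and suppose that $|hx|\le R\sigma$. If $(2R+3)s^b+(s')^b\le\sigma^b$, then $gh\in S(\sigma)$.
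\end{lem}

\begin{proof}
Since $(s')^b(s'+|u|)^a\le\sigma+|u|$, we have $|hu|\le(R+1)\sigma+2|u|$. Therefore
$$s+|hu|+|hv|\le(2R+3)(\sigma+|u|+|v|).$$
The error of $gh$ at $(u,v)$ is at most the error of $h$ at $(u,v)$ plus the error of $g$ at $(hu,hv)$. This sum is at most $\big((s')^b+(2R+3)s^b\big)(\sigma+|u|+|v|)^a$.
\end{proof}

We will apply Lemma \ref{crit} to the triples
$$p_m=(2^{-m}X,\,x,\,S(2^m)).$$
Consider a limit trajectory, given by $m_i\to\infty$. After passing to a subsequence, $(2^{-m_i}X,x)$ converges to a cone $(Y,y)$, and for every $m\in\Z$ the sets $S(2^{m_i+m})$ converge, along this same convergence, to a set $S_m$ of maps of $Y$. By Lemma \ref{cone_hom}, $S_m$ is a closed subset of $\Isom(Y)$. The trajectory is
$$q_m=(2^{-m}Y,\,y,\,S_m),\qquad\dots\subset S_{m-1}\subset S_m\subset\cdots.$$
We define
$$G^-=\bigcap_mS_m,\qquad G^+=\overline{\bigcup_mS_m}.$$

\begin{lem}\label{groups}
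$G^-$ and $G^+$ are closed transitive subgroups of $\Isom(Y)$. Moreover, $G^-S_l\subset S_{l+1}$ for all $l$.
\end{lem}

\begin{proof}
The limits of the maps in Definition \ref{def_trans} lie in $G^-$, so $G^-y=Y$. Passing to the limit in Lemma \ref{compose}, we obtain the following: if $g\in S_j$, $h\in S_l$, $m\ge\max(j,l)$ and
$$\big(2^{1-m}d(hy,y)+4\big)\,2^{jb}+2^{lb}\le2^{mb},$$
then $gh\in S_m$. Letting $j\to-\infty$ with $m=l+1$ gives $G^-S_l\subset S_{l+1}$. In particular $G^-$ is closed under products. Taking $m$ large shows that $G^+$ is closed under products too.

Let $P$ be either of the two sets. The elements of $P$ that fix $y$ form a compact subsemigroup of a topological group, and hence a group. Given $g\in P$, choose $h\in P$ with $hy=g^{-1}y$. Then $gh$ fixes $y$, so $g^{-1}=h(gh)^{-1}\in P$.
\end{proof}

Let $K$ be the stabilizer of $y$ in $G^-$, and let $\bar K\le O(N_-)$ be its image. We apply Lemma \ref{large_end} to $G=G^+$. By Proposition \ref{dim}, $\dim\tN=n=\dim Y$. So we may identify $Y$ with $\tN$ and $y$ with $e$, and then
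\begin{equation}\label{inclusions}
G^+\subset\tN\rtimes L,\qquad K\subset G^+\cap L.
\end{equation}
We can now determine both ends of the trajectory.

\begin{lem}\label{ends}
(1) Every limit of $q_m$ as $m\to-\infty$ is $(N_-,e,N_-\rtimes\bar K)$.\\
(2) Every limit of $q_m$ as $m\to+\infty$ is $(N_+,e,N_+\rtimes L)$, for some Carnot metric on $N_+$.
\end{lem}

\begin{proof}
We work along the given sequence of integers $m$ and pass to subsequences freely. Let $S$ be the limit of the sets $S_m$.

(1) Suppose that $g_m\in S_m$ has a limit on $N_-$. Then $d(g_my,y)=O(2^m)$, so $g_m$ subconverges in $\Isom(Y)$ to an isometry $h$ that fixes $y$. The sets $S_m$ are closed and nested, so $h\in K$. By Lemma \ref{small_end}, $S\subset N_-\rtimes\bar K$.

Conversely, let $p\in N_-$ and $h\in K$. Choose $g_m\in G^-$ such that $g_my$ converges to $p$. We may assume that $g_m\to h'\in K$ in $\Isom(Y)$. The elements $g_m(h')^{-1}h$ lie in $G^-\subset S_m$. They subconverge on $N_-$ to the isometry that sends $e$ to $p$ and has linear part $\bar h$.

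(2) Since $S_m\subset G^+$, Lemma \ref{large_end} gives $S\subset N_+\rtimes L$.

Conversely, let $p\in N_+$ and $l\in L$. Choose $g_m\in G^-$ such that $g_my$ converges to $p$. We may assume that $\ell(g_m)\to l'\in L$. The union of the sets $\ell(S_j)$ is dense in $L$, so there are $j$ and $f\in S_j$ with $\ell(f)$ as close as we wish to $(l')^{-1}l$. By Lemma \ref{groups}, $g_mf\in S_{j+1}\subset S_m$ for large $m$. These elements subconverge to the isometry that sends $e$ to $p$ and has linear part $l'\ell(f)$. As $S$ is closed, it contains the isometry that sends $e$ to $p$ and has linear part $l$.
\end{proof}

The following proposition gives Theorem \ref{thm_steps}(2).

\begin{prop}\label{nilpotent}
For every limit trajectory, $K=L$. Consequently, the distance on $Y=\tN$ is left-invariant.
\end{prop}

\begin{proof}
Fix $k\ge1$. We divide the triples $(N,e,N\rtimes H)$, where $N$ is a Carnot group of dimension $n$ and $H\le O(N)$ is closed, according to the value of $I_k(H)\in\{0,\dots,n^k\}$. By Lemma \ref{carnot_cpt}, this gives finitely many disjoint compact sets. We list them in order of decreasing $I_k$.

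By Lemma \ref{ends}, a limit trajectory approaches one of these sets at each end. Recall that $\tr\,\bar h=\tr\,dh_y$ for $h\in K$, and that $T_yY=\n$. So the values of $I_k$ at $-\infty$ and at $+\infty$ are respectively
$$\dim(\n^{\otimes k})^K\quad\text{and}\quad\dim(\n^{\otimes k})^L.$$
By (\ref{inclusions}), the first is at least the second. Lemma \ref{crit} shows that they are equal.

Thus $K$ and $L$ have the same invariants in every tensor power of $\n$. Under left multiplication, $\mathrm{End}(\n)$ is a sum of copies of the self-dual representation $\n$. Hence every $K$-invariant polynomial on $\mathrm{End}(\n)$ is $L$-invariant. The invariant polynomials of a compact group separate its orbits. So the $K$-orbit and the $L$-orbit of the identity matrix coincide, that is, $K=L$.

Now $G^+$ is a subgroup of $\tN\rtimes L$ that contains $L$ and is transitive on $\tN$. Therefore $G^+=\tN\rtimes L$, and left translations are isometries.
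\end{proof}

Every asymptotic cone occurs, up to scaling, in a limit trajectory of the triples $p_m$. So Proposition \ref{nilpotent} applies to all of them.

\begin{rem}
The proof uses more than the homogeneity of the cones in two places. First, a map that is almost isometric at one scale stays almost isometric at all larger scales. This gives the inclusion $K\subset L$. Second, the admissible error $s^b$ grows by a definite factor when the scale doubles. This lets us compose maps, so that the sets $S_m$ become groups at both ends. A rotation that appears in $Y$ enlarges $L$ beyond $K$. Lemma \ref{crit} shows that this cannot happen at arbitrarily large scales, because $X$ has no way to lose the rotation afterwards.
\end{rem}

Next we prove Theorem \ref{thm_steps}(3).

\begin{prop}\label{carnot}
All asymptotic cones of $X$ are Carnot groups, and they have the same type.
\end{prop}

\begin{proof}
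Let $Y=\tN$ be an asymptotic cone. By Proposition \ref{nilpotent}, its distribution $\Delta$ is left-invariant. Put $V_1=\Delta_e$ and $V_{j+1}=[V_1,V_j]$. Then $V_j\subset\gamma_j$ and $\Delta^j_e=V_1+\dots+V_j$. Since $V_1$ generates $\n$,
$$\Delta^j_e+\gamma_{j+1}=\n\quad\text{for all }j\ge0.$$
It follows that
\begin{equation}\label{Q}
Q(N_-)=\sum_{j\ge0}(n-\dim\Delta^j_e)\le\sum_{j\ge0}\dim\gamma_{j+1}=Q(N_+).
\end{equation}

We apply Lemma \ref{crit} to the sequence $(2^{-m}X,x)$. This time we divide the Carnot groups of dimension $n$ according to the value of $Q$, in increasing order. These sets are compact by Lemma \ref{carnot_cpt}. We conclude that equality holds in (\ref{Q}) for every $Y$.

Equality means that $\Delta^j_e\cap\gamma_{j+1}=0$ for all $j$. In particular $V_j\cap\gamma_{j+1}=0$, so the sum of the $V_j$ is direct. It is all of $\n$ because $V_1$ generates. Thus $\n=\bigoplus_jV_j$ is a stratification, and $Y$ is a Carnot group.

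Every limit trajectory of $(2^{-m}X,x)$ is now constant. We apply Lemma \ref{crit} once more, with the Carnot groups of dimension $n$ divided according to their type, in any order. It shows that only one type occurs.
\end{proof}

\begin{proof}[Proof of Theorem A]
By Proposition \ref{carnot}, it remains to compute the growth degree. Let $Q$ be the common Hausdorff dimension of the cones, and fix $\lambda\ge10$. We compare Haar measures in a Carnot group of Hausdorff dimension $Q$. A maximal $1/2$-separated subset of a ball of radius $\lambda$ has at most $(5\lambda)^Q$ points. A maximal $5$-separated subset of a ball of radius $\lambda/2$ has at least $(\lambda/10)^Q$ points.

By Lemma \ref{cone_hom}, the cones with arbitrary base points are such Carnot groups. Hence there is $r_0\ge1$ such that for all $r\ge r_0$ and all $z\in X$:\\
(i) $B_{\lambda r}(z)$ is covered by at most $(5\lambda)^Q$ balls of radius $r$;\\
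(ii) $B_{\lambda r}(z)$ contains at least $(\lambda/10)^Q$ balls of radius $r$ whose mutual distances exceed $2r$.

Iterating these statements, we obtain for all $j\ge1$
$$(\lambda/10)^{Qj}\le V(x,\lambda^jr_0)\le(5\lambda)^{Qj}\sup_zV(z,r_0).$$
The supremum is finite because $X$ is doubling. So every limit point of $\log V(x,r)/\log r$ as $r\to\infty$ lies between $Q\log(\lambda/10)/\log\lambda$ and $Q\log(5\lambda)/\log\lambda$. Letting $\lambda\to\infty$ completes the proof.
\end{proof}

Our method controls only discrete invariants. It does not prevent the norm or the structure constants of the cone from varying slowly with the scale. We expect that this does not happen.

\begin{conj}\label{conj}
A doubling $O(r^a)$-transitive length space has a unique asymptotic cone. If $a=0$, then it is quasi-isometric to a nilpotent Lie group.
\end{conj}

\appendix

\section{Homogeneous cones with non-integer growth}\label{app}

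We prove Theorem B. Let $\alpha=Q-3\in(0,1)$. Put $A_j=A_0+j$, where $A_0$ is an integer with $A_0^{1-\alpha}\ge2$, and define
$$r_0=1,\qquad r_j=A_1\cdots A_j,\qquad\lambda_j=A_j^{-\alpha},\qquad\rho_j=\lambda_jr_j.$$
Then $\rho_j\ge2r_{j-1}$, and $r_{j-1}\ll\rho_j\ll r_j$ as $j\to\infty$.

Let $R(\theta)$ be the rotation of $\R^2$ by the angle $\theta$, and let $\D$ be the closed unit disc. For $u\in\R$ and $k\ge j\ge0$, put
$$D_j=\mathrm{diag}(1,\lambda_j),\qquad M_j(u)=R(u/r_j)D_j\qquad(j\ge1),$$
$$P_{j,k}(u)=(D_1\cdots D_k)^{-1}M_k(u)\cdots M_{j+1}(u).$$
The matrix $P_{j,k}P_{j,k-1}^{-1}$ is the conjugate of $R(u/r_k)$ by $D_1\cdots D_k$. It differs from the identity by at most $|u|r_k^{\alpha-1}$, which is summable in $k$. So $P_j=\lim_kP_{j,k}$ exists, and
$$P_{j-1}=P_jM_j,\qquad\det P_j=r_j^\alpha.$$
The logarithmic derivatives $Z_j=P_{j,k}^{-1}P_{j,k}'$ satisfy $Z_k=0$ and
$$\|Z_j\|\le\lambda_{j+1}^{-1}\big(\|Z_{j+1}\|+r_{j+1}^{-1}\big).$$
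By downward induction on $j$, we get $\|Z_j\|\le2/\rho_{j+1}$. Therefore
\begin{equation}\label{slow}
\|P_j(u')^{-1}P_j(u)-\mathrm{Id}\|\le\exp(2|u-u'|/\rho_{j+1})-1.
\end{equation}

Let $X=\R\times\R^2$, with coordinates $(u,w)$ and length element $|du|+\|dw\|_u$, where $\|\cdot\|_u$ is the norm with unit ball $E(u)=P_0(u)\D$. For a compact interval $I$, let $C(I)$ be the convex hull of the sets $E(u)$ with $u\in I$, and let $\|\cdot\|_I$ be the norm with unit ball $C(I)$. Sorting paths by the range $I$ of their first coordinate, we find
\begin{equation}\label{distance}
d((u,w),(u',w'))=\inf_{I\ni u,u'}\big(2|I|-|u-u'|+\|w-w'\|_I\big).
\end{equation}
Let $X_j$ be the space defined in the same way from the ellipses $M_j(u)\D$, and let $C_j(I)$ be the corresponding convex hulls. The space $X_j$ is homogeneous, because the maps $(u,w)\mapsto(u+\tau,R(\tau/r_j)w+w')$ are isometries.

\begin{lem}\label{hulls}
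Let $s_i\to\infty$ and $u_i\in\R$. Choose $j=j(i)$ with $\sqrt{r_{j-1}\rho_j}\le s_i<\sqrt{r_j\rho_{j+1}}$. Fix $\epsilon>0$. Then, uniformly over intervals $I\subset[u_i-s_i/\epsilon,u_i+s_i/\epsilon]$ with $|I|\ge\epsilon s_i$,
$$(1-o(1))\,C_j(I)\subset P_j(u_i)^{-1}C(I)\subset(1+o(1))\,C_j(I).$$
\end{lem}

\begin{proof}
Note that $j\to\infty$ and $r_{j-1}\ll s_i\ll\rho_{j+1}$. We have
$$P_j(u)^{-1}E(u)=M_j(u)\,E'(u),\qquad E'(u)=M_{j-1}(u)\cdots M_1(u)\D\subset\D.$$
If $u\in2\pi r_{j-2}\Z$, then $M_1(u),\dots,M_{j-2}(u)$ fix the vector $(1,0)$, so $E'(u)$ contains $R(u/r_{j-1})(1,0)$. Hence the convex hull of the sets $E'(u)$ over any interval of length $2\pi r_{j-1}$ contains a regular $A_{j-1}$-gon inscribed in $\D$. For $u,u'$ in such an interval,
$$M_j(u')^{-1}M_j(u)=\mathrm{Id}+O(r_{j-1}/\rho_j)=\mathrm{Id}+o(1).$$
The interval $I$ is a union of such intervals. So the convex hull of the sets $P_j(u)^{-1}E(u)$ with $u\in I$ lies between $(1-o(1))C_j(I)$ and $C_j(I)$.

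It remains to replace $P_j(u)$ by $P_j(u_i)$. By (\ref{slow}), this moves each point by $O(s_i/\rho_{j+1})$. The set $C_j(I)$ contains $\pm R(u/r_j)(1,0)$ for all $u\in I$, so it contains a disc about the origin of radius $c(\epsilon)\min(1,s_i/r_j)$. This radius is much larger than $s_i/\rho_{j+1}$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem B]
Let $s_i\to\infty$ and $(u_i,w_i)\in X$, and choose $j$ as in Lemma \ref{hulls}. Consider the map
$$X\to X_j,\qquad(u,w)\mapsto\big(u,P_j(u_i)^{-1}(w-w_i)\big).$$
On balls of radius $O(s_i)$ about the base points, only intervals within $O(s_i)$ of $u_i$ matter in (\ref{distance}). Requiring $|I|\ge\epsilon s_i$ changes the infimum by at most $2\epsilon s_i$. So by Lemma \ref{hulls}, this map is an $o(s_i)$-Gromov--Hausdorff approximation on these balls.

Next we estimate volumes. Write $I_s=[u-s,u+s]$. By (\ref{distance}),
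$$I_{s/8}\times\big(w+\tfrac s2C(I_{s/8})\big)\subset B_s(u,w)\subset I_s\times\big(w+sC(I_s)\big).$$
The area of $C_j(I)$ is comparable to $\min(1,\max(\lambda_j,|I|/r_j))$, and $\det P_j=r_j^\alpha$. So by Lemma \ref{hulls}, the Lebesgue measure of a ball of large radius $s$ is comparable to $s^3v(s)$, uniformly in the center, where
$$v(s)=r_{j-1}^\alpha\ \text{ on }[r_{j-1},\rho_j],\qquad v(s)=r_j^{\alpha-1}s\ \text{ on }[\rho_j,r_j].$$
By (\ref{slow}) with $j=0$, the same estimate holds for $s\ge1/4$ in any bounded range, if we set $v(s)=1$ for $s\le1$.

The function $v$ is continuous and nondecreasing, and $v(2s)\le2v(s)$. Therefore $X$ is doubling, and $V(\cdot,s)$ is comparable to $s^3v(s)$. Since $v(r_j)=r_j^\alpha$ and $\log r_{j+1}/\log r_j\to1$, the growth degree is $3+\alpha=Q$.

Finally, by the first paragraph, every asymptotic cone of $X$ is a pointed limit of the homogeneous spaces $s_i^{-1}X_{j(i)}$. It is proper because $X$ is doubling. By the Arzel\`a--Ascoli theorem it is homogeneous.
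\end{proof}

\end{document}
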